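\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\LL}{\mathbb L}
\newcommand{\BB}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\DD}{\mathcal D}
\newcommand{\EE}{\mathcal E}
\newcommand{\GG}{\mathscr G}
\newcommand{\HH}{\mathscr H}
\newcommand{\II}{\mathcal I}
\newcommand{\JJ}{\mathcal J}
\newcommand{\MM}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\TT}{\mathcal T}
\newcommand{\UU}{\mathcal U}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fr}{\mathfrak r}
\newcommand{\ball}{\mathsf B}
\newcommand{\dd}{\mathrm d}
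\newcommand{\e}{\mathrm e}
\newcommand{\slb}{\sqrt{\log b}}
\newcommand{\DP}{\operatorname{DP}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\hm}{\operatorname{hm}}
\newcommand{\lawto}{\overset{\rm law}\longrightarrow}
\newcommand{\step}[1]{\smallskip\noindent\textsl{#1}}

\begin{document}

\title[Local-time extremal process]{Extremal process of the local time of simple random walk on a regular tree and in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the extremal process of the square-root local time of simple random walk. For the walk on a regular tree of depth~$n$, run until it has spent a fixed time~$t$ at the root, Abe and Biskup obtained a decorated Poisson limit. We extend their theorem to~$t$ growing with~$n$ at an arbitrary rate. We then prove the corresponding theorem for the walk on~$\Z^2$ stopped on leaving a domain. The intensity is the critical Brownian multiplicative chaos and, in continuous time, the decorations are those of the Gaussian Free Field. As a consequence, the number of visits of the planar walk to its most visited site has a randomly shifted Gumbel limit, as conjectured by Jego. Both geometries are treated through a single estimate for the local time conditioned on its value at one point.
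\end{abstract}

\maketitle

\section{Introduction and results}

Run a simple random walk on a large graph up to a suitable stopping time and record how long it has stayed at each vertex. We are interested in the vertices where this local time is close to its maximum. On~$\Z^2$ the question goes back to Erd\H os and Taylor~\cite{ET}. A regular tree offers a more tractable version, which was recently analyzed by Abe and Biskup~\cite{AB}.

To state their result, let~$\sigma$ be a finite measure on a compact set~$E$, let $\alpha>0$ and let~$\DD$ be a law on point measures on~$(-\infty,0]$ with a point at zero. We write $\DP_\alpha(\sigma,\DD)$ for the decorated Poisson process
\[
\sum_{i,j}\delta_{x_i}\otimes\delta_{s_i+d^{(i)}_j},
\]
where the $(x_i,s_i)$ form a Poisson process of intensity $\sigma(\dd x)\otimes\e^{-\alpha s}\dd s$ and the $\sum_j\delta_{d_j^{(i)}}$ are independent samples from~$\DD$. A random~$\sigma$ is sampled first. In our theorems, point measures converge in the vague topology of $E\times(-\infty,\infty]$, so the maxima converge as well.

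Let~$\T_n$ be the tree of depth~$n$ and forward degree~$b\ge2$, with root~$\varrho$ and set of leaves $\LL_n=\{0,\dots,b-1\}^n$. Put $\theta_n(x):=\sum_ib^{-i}x_i$. Start at~$\varrho$ the walk that crosses each edge at unit rate, and let $L_t(x)$ be the time it has spent at~$x$ when its time at~$\varrho$ reaches~$t$. By \cite[Theorem~1.2]{AB}, written without the conditioning on reaching the leaves, for each fixed~$t>0$
\begin{equation}
\label{E:AB1}
\sum_{x\in\LL_n}\delta_{\theta_n(x)}\otimes\delta_{\sqrt{L_t(x)}-n\slb+(\log n)/\slb}\ \lawto\ \DP_{2\slb}(Z_t,\DD).
\end{equation}
Here~$\DD$ is the cluster law of the Branching Random Walk~$h$ on the tree with $\NN(0,1/2)$ steps and, for a constant $\widetilde C_\star\in(0,\infty)$,
\begin{equation}
\label{E:AB2}
\widetilde C_\star\,b^{-2n}\sum_{x\in\LL_n}\bigl(n\slb-\sqrt{L_t(x)}\bigr)^+L_t(x)^{1/4}\,\e^{2\slb\sqrt{L_t(x)}}\,\delta_{\theta_n(x)}\ \lawto\ Z_t.
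\end{equation}
The measure~$Z_t$ is finite, and it is non-zero with positive probability.

Two problems remain open in~\cite{AB}. The first is to let~$t$ grow with~$n$. The second, which motivated the tree model, is to treat the walk on~$\Z^2$. We solve both.

\subsection{Random walk on the tree}
For $t\in(0,\infty)$ set $\widehat Z_t:=t^{-1/4}\e^{-2\slb\sqrt t}Z_t$ and
\begin{equation}
\label{E:mnt}
m_n(t):=\sqrt t+n\slb-\frac{3\log n}{4\slb}-\frac1{4\slb}\log\Bigl(\frac n{\sqrt t}+\frac1{\slb}\Bigr).
\end{equation}
For $t=\infty$ we use the derivative-martingale measure of the Branching Random Walk,
\begin{equation}
\label{E:W}
\widehat Z_\infty:=\widetilde C_\star\lim_{n\to\infty}b^{-2n}\sum_{x\in\LL_n}\bigl(n\slb-h(x)\bigr)\e^{2\slb\,h(x)}\,\delta_{\theta_n(x)}.
\end{equation}
This weak limit exists a.s., by the convergence of the derivative martingale in each subtree~\cite{BK}.

\begin{theorem}
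\label{thm-tree}
For every sequence $t_n\to t\in(0,\infty]$,
\[
\sum_{x\in\LL_n}\delta_{\theta_n(x)}\otimes\delta_{\sqrt{L_{t_n}(x)}-m_n(t_n)}\ \underset{n\to\infty}\lawto\ \DP_{2\slb}(\widehat Z_t,\DD).
\]
Moreover, $\widehat Z_t$ tends in law to~$\widehat Z_\infty$ as $t\to\infty$.
\end{theorem}

For $t_n=o(n^2)$ the centering agrees up to~$o(1)$ with the one proposed in \cite[Section~1.3]{AB}, so both conjectures made there hold. The restriction $t_n=o(n^2)$ is not needed: the correction that appears at $t_n\asymp n^2$ is absorbed by the term $1/\slb$ inside the last logarithm of~\eqref{E:mnt}. The remaining regime $t_n\to0$ is degenerate, since then the walk does not leave the root.

\subsection{Random walk in the plane}
Let $D\subset\R^2$ be a bounded simply connected domain containing the origin. For real $N>0$ put $D_N:=\{x\in\Z^2\colon\dist(x,ND^{\rm c})>1\}$. Let $(S_i)_{i\ge0}$ be simple random walk started at~$0$, and let $V_N(x)$ be the number of its visits to~$x$ before it leaves~$D_N$. Attach to the visits independent exponential holding times of mean one, and let $\ell_N(x)$ be~$\pi$ times the total time at~$x$. The centering is
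\[
m_N:=2\log N-\log\log N.
\]

The path $t\mapsto S_{\lfloor2N^2t\rfloor}/N$ tends to a standard planar Brownian motion~$B$. Let~$\tau_D$ be its exit time from~$D$. Let $L_{z,\epsilon}:=\lim_{r\downarrow0}\frac1{2r}\int_0^{\tau_D}1_{\{||B_t-z|-\epsilon|\le r\}}\dd t$ if the circle of radius~$\epsilon$ about~$z$ lies in~$D$, and $L_{z,\epsilon}:=0$ otherwise. Jego \cite[Theorem~1.1]{J1} proved that, as $k\to\infty$, the signed measures
\begin{equation}
\label{E:Jego}
\sqrt k\,(2k-a_z)\,\e^{2a_z-2k}\,\dd z,\qquad a_z:=\bigl(\e^kL_{z,\e^{-k}}\bigr)^{1/2},
\end{equation}
on~$D$ converge weakly in probability. The limit~$\mu^D$ is the \emph{critical Brownian multiplicative chaos}. It is a.s.\ a non-negative measure without atoms, and $0<\mu^D(D)<\infty$.

Let~$\fa$ be the potential kernel of~$\Z^2$, normalized so that $\fa(y)=\log|y|+\kappa_0+O(|y|^{-2})$. Let~$\varphi$ be the Gaussian Free Field (GFF) pinned at the origin, with covariance $\fa(y)+\fa(y')-\fa(y-y')$. Biskup and Louidor \cite[Theorem~2.3]{BL1} showed that the shape of the GFF around a high local maximum has the law
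\begin{equation}
\label{E:nu}
\nu:=\lim_{r\to\infty}P\bigl(\varphi+2\fa\in\cdot\,\big|\,\varphi_y+2\fa(y)\ge0\text{ for all }|y|\le r\bigr).
\end{equation}
Write~$\DD_\nu$ for the law of $\sum_y\delta_{-\phi_y}$ when~$\phi$ has law~$\nu$.

\begin{theorem}
\label{thm-plane}
There is a constant $c_\bullet\in(0,\infty)$, independent of~$D$, such that
\[
\eta_N:=\sum_{x\in D_N}\delta_{x/N}\otimes\delta_{\sqrt{\ell_N(x)}-m_N}\ \underset{N\to\infty}\lawto\ \DP_2(c_\bullet\mu^D,\DD_\nu).
\]
The convergence is joint with that of the rescaled path to~$B$, the limit process being sampled conditionally on~$B$.
\end{theorem}

\subsection{The most visited site}
The holding times perturb the square-root local time by a quantity of order one. The discrete-time walk therefore needs its own statement.

\begin{theorem}
\label{thm-disc}
There are $c_\circ\in(0,\infty)$ and a law~$\DD_\circ$, independent of~$D$, such that Theorem~\ref{thm-plane} holds with $(\pi V_N,c_\circ,\DD_\circ)$ in place of $(\ell_N,c_\bullet,\DD_\nu)$. In particular, for all $s\in\R$,
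\begin{equation}
\label{E:max}
P\Bigl(\max_x\sqrt{\pi V_N(x)}\le m_N+s\Bigr)\underset{N\to\infty}\longrightarrow E\exp\bigl\{-\tfrac12c_\circ\,\mu^D(D)\,\e^{-2s}\bigr\}.
\end{equation}
\end{theorem}

For a square, \eqref{E:max} is the limit law predicted in \cite[Conjecture~1]{J1}. The point-process part of that conjecture holds once the decorations are added. We can also treat the original setting of Erd\H os and Taylor.

\begin{corollary}
\label{cor-ET}
Let $V_T^\star$ be the number of visits of $(S_i)_{i\le T}$ to its most visited site. Then
\[
\frac1{\log T}\Bigl(\pi V_T^\star-\bigl((\log T)^2-2\log T\,\log\log T\bigr)\Bigr)\ \underset{T\to\infty}\lawto\ \log\mathcal Z+\mathsf G,
\]
where~$\mathsf G$ is a standard Gumbel variable independent of~$\mathcal Z$, and $0<\mathcal Z<\infty$ a.s. For each disc~$D$ centered at the origin, $\mathcal Z=\frac12c_\circ\,\mu^D(D\smallsetminus B[1,\tau_D])$ on $\{\tau_D>1\}$.
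\end{corollary}

We do not evaluate $c_\bullet$ or~$c_\circ$. The pair $(c_\circ,\DD_\circ)$ is identified implicitly: moving each point of the discrete-time limit by an independent $\NN(0,\pi/4)$ variable produces the continuous-time limit.

\section{Connections, discussion and outline}

\subsection{Earlier work}
Erd\H os and Taylor~\cite{ET} conjectured that $V_T^\star/(\log T)^2\to1/\pi$, and Dembo, Peres, Rosen and Zeitouni~\cite{DPRZ} proved it. Jego found the scaling limit of the thick points below the maximal level~\cite{J2} and constructed~$\mu^D$~\cite{J1}. Rosen~\cite{R} proved tightness for the analogous maximum of the Brownian occupation measure. To our knowledge, no limit law was known for the maximal local time in the plane. The opposite extreme, the cover time, is better understood. Limit laws for it are known on the tree~\cite{CLS}, in wired planar domains~\cite{LS} and on the torus~\cite{DRZ,Zhou}.

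On the tree, Abe~\cite{A} described the extreme local maxima for $t\ge cn\log n$, and found the $t$-dependent centering and its correction at $t\asymp n^2$. Biskup and Louidor~\cite{BL2} obtained the law of the maximum for $t=o(n^2)$ and the convergence of the total mass of~$\widehat Z_t$. They also report an unpublished identification of the clusters for $t\ge cn\log n$ by Abe and Biskup. We use \eqref{E:AB1} and~\eqref{E:AB2} for finite~$t$ and to identify the constant and the cluster law in Theorem~\ref{thm-tree}.

\subsection{Proof baseline}
We collect the other results that we quote. On a network, the walk crosses each edge at a rate equal to its conductance, and the GFF has the Green function of this walk as its covariance. From now on \emph{local time} means twice the time spent.

\begin{lemma}[Isomorphism theorem]
\label{lem-iso}
Let $o,\partial$ be non-adjacent vertices of a finite network at effective resistance~$g$, and let $M,a\ge0$. Take the following independent objects:
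\begin{itemize}
\item the Poisson process of excursions from~$o$ to~$o$ avoiding~$\partial$, up to local time~$M^2$ at~$o$;
\item the Poisson process of excursions from~$\partial$ to~$\partial$ avoiding~$o$, up to local time~$a^2$ at~$\partial$;
\item a Poisson$(aM/g)$ number of independent excursions from~$o$ to~$\partial$, called crossings;
\item a GFF~$h'$ vanishing on $\{o,\partial\}$.
\end{itemize}
Off $\{o,\partial\}$, the total local time of these paths plus~$(h')^2$ has the law of~$\Phi^2$, where~$\Phi$ is the GFF with boundary values~$M$ at~$o$ and~$a$ at~$\partial$.
\end{lemma}

\begin{proof}
This is the two-point case of Aru, Lupu and Sep\'ulveda \cite[Proposition~2.3]{ALS}, which extends the second Ray--Knight theorem of~\cite{EKMRS}.
\end{proof}

We give the edges of~$\Z^2$ conductance $1/(2\pi)$ and those of the tree conductance~$1/\omega$, where $\omega:=\frac12\log b$. The local time is then~$\ell_N$ in the plane and $(\log b)L_t$ on the tree.

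\begin{lemma}
\label{lem-low}
Consider the GFF with zero boundary values on a square of $\e^{2t+O(1)}$ vertices, or on a $b$-ary tree with that many leaves and value zero at the root. Its maximum over the square, respectively the leaves, exceeds $2t-t^{1/10}$ with probability at least $1-C\exp\{-ct^{1/10}\}$.
\end{lemma}

\begin{proof}
See \cite{BZ} and \cite[Theorem~1.1]{Ding} for the square and \cite[Theorem~3]{ABR} for the tree.
\end{proof}

Let $\ball(x,R):=\{y\in\Z^2\colon|y-x|<R\}$. We use the following standard facts from \cite[Chapters~4, 6 and~7]{LL}, along with the Beurling estimate.
\begin{enumerate}
\item[(P1)] The Green function~$G$ of $\ball(0,R)$ obeys $G(0,y)=\log R+\kappa_0-\fa(y)+O(1/R)$ and $G(y,y)\le\log R+C$. On $\ball(0,R/2)$ we have $G(y,y')=\log R-\fa(y-y')+O(1)$.
\item[(P2)] From $r\le|y|\le R$, the walk hits $\ball(0,r)$ before leaving $\ball(0,R)$ with probability $(\log(R/|y|)+O(1/r))/\log(R/r)$.
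\item[(P3)] For $|y|\le R/2$, the exit law of $\ball(0,R)$ from~$y$ is $1+O(|y|/R)$ times that from~$0$. For $|y|\ge4r$, the hitting law of $\ball(0,r)$ from~$y$ is $1+O(\frac r{|y|}\log\frac{|y|}r)$ times the harmonic measure from infinity, denoted~$\hm$.
\item[(P4)] $S$ and~$B$ can be coupled so that $\sup_{t\le N}|S_{\lfloor2N^2t\rfloor}/N-B_t|\le N^{-1/2}$ with probability tending to one.
\end{enumerate}

\subsection{Strategy}
Abe and Biskup apply the isomorphism theorem in the last few generations of the tree. We apply it on all but the outermost scales, after conditioning on the local time at a candidate maximum. The conditioned field is then Gaussian up to an error that is~$o(1)$ near the candidate and small on the diffusive scale elsewhere. This gives the exact asymptotic probability that the candidate is a local maximum. The conditioning, and the ballot problem it leads to, are modeled on the analysis of the GFF in~\cite{BL1}; see also \cite[Section~6]{AB}.

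Summing over the candidates reproduces the derivative-martingale density at a mesoscopic scale. In the plane, the larger scales are thus supplied by Jego's theorem. At the mesoscopic scale the relevant values already lie far below the natural barrier, so crude barrier estimates suffice. The decoupling of excursions, familiar from~\cite{DPRZ}, is needed only at that scale.

\subsection{Outline}
Section~\ref{sec-3} states the one-point estimate. Assuming it, we prove Theorem~\ref{thm-tree} in Section~\ref{sec-4}, Theorem~\ref{thm-plane} in Section~\ref{sec-5} and the discrete-time results in Section~\ref{sec-6}. The estimate itself is proved in Section~\ref{sec-7}.

\section{The one-point estimate}
\label{sec-3}

The large parameter~$n$ is the depth of the tree or, in the plane, $n:=\log N$. A quantity is \emph{negligible} if it is $o(n^{-p})$ for every~$p$. We fix
\[
\Delta:=n^{0.1},\qquad J:=n^{0.4},\qquad\UU:=[n^{0.2},n^{0.49}].
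\]

\subsection{Cells}
A \emph{cell} is a network $U\cup\{\partial\}$ with a center~$o$, a set of \emph{sites}, a \emph{core}~$K$ and a family of \emph{probes} $Q\subset U$, each with a scale~$j(Q)$. There are two kinds.

In a \emph{planar cell}, $U=\ball(o,R)$ and~$\partial$ is its complement collapsed to one vertex. All vertices of~$U$ are sites. The core is a ball about~$o$ of radius between $Rn^{-200}$ and~$R/2$. The probes are the dyadic squares with $o\in Q\subset K$ and side $\e^{j(Q)}\ge\e^J$.

A \emph{tree cell} is a $b$-ary tree with root~$\partial$, and~$o$ is a leaf. The sites are the leaves, and so is the core. The probes are the single ancestors of~$o$ in~$U$ with $j(Q)\ge J$, where $j(Q)$ is~$\omega$ times the height above~$o$.

Let~$G$ be the Green function killed at~$\partial$ and put $g:=G(o,o)$. We always assume $cn\le g\le Cn$. We view the sites as a subset of an infinite set~$\mathbb S$ with marked point~$o$, namely $\Z^2$ or the leaves of the canopy tree. A function on $\R^{\mathbb S}$ is \emph{local} if it depends on finitely many coordinates.

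Let $P^a$ be the law of the local time~$\ell$ of the walk started at~$\partial$ and stopped when $\ell(\partial)=a^2$. Then $\ell(o)$ is the sum of a Poisson$(a^2/2g)$ number of exponential variables of mean~$2g$. So, on $(0,\infty)$, the variable $\sqrt{\ell(o)}$ has density
\begin{equation}
\label{E:dens}
\frac ag\,I_1\Bigl(\frac{aM}g\Bigr)\e^{-(a^2+M^2)/2g}\le\sqrt{\frac a{2\pi gM}}\,\e^{-(M-a)^2/2g},
\end{equation}
where~$I_1$ is the modified Bessel function. The ratio of the two sides tends to one as $aM/g\to\infty$. The Chernoff bound gives
\begin{equation}
\label{E:tail}
P^a\bigl(\sqrt{\ell(o)}\ge M\bigr)\le\e^{-((M-a)^+)^2/2g}\le\e^{2g+2a-2M}.
\end{equation}
These formulas hold on any network and for any~$g$.

\subsection{The key proposition}
Write $P^{a,M}$ for~$P^a$ conditioned on $\ell(o)=M^2$, and $\ell(Q)$ for the average of~$\ell$ over~$Q$. Let $\phi_y:=\sqrt{\ell(o)}-\sqrt{\ell(y)}$. Given a centering~$m$, define
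\[
\MM:=\{\phi_y\ge0\text{ for all }y\in K\},\qquad
\BB:=\bigl\{\sqrt{\ell(Q)}\le m-2j(Q)+\Delta\text{ for all probes }Q\bigr\}.
\]
Let $\II_{r,\lambda}$ be the event that $\phi_y>\lambda$ for all sites~$y$ at distance more than~$r$ from~$o$.

\begin{proposition}
\label{prop-key}
For each kind of cell there is a finite non-zero measure~$\Xi$ on $[0,\infty)^{\mathbb S}$ with the following properties. They hold uniformly in the cell, in $a\ge n^{0.94}$, in $M=a+2g+v$ with $|v|\le2n^{0.49}$, and in~$m$ with $|m-M|\le\log^2n$.
\begin{enumerate}
\item If $v\ge\frac12n^{0.2}$ and $F\ge0$ is bounded, local and uniformly continuous, then
\[
\frac g{2v}\,E^{a,M}\bigl(F(\phi);\MM\cap\BB\bigr)\underset{n\to\infty}\longrightarrow\Xi(F).
\]
\item If $v\ge\frac12n^{0.2}$ and $\lambda>0$, then $\frac gvP^{a,M}(\MM\cap\BB\smallsetminus\II_{r,\lambda})\to0$ as $n\to\infty$ and then $r\to\infty$.
\item $P^{a,M}(\MM\cap\BB)\le C(v+3\Delta)^+/g+\epsilon_n$ with~$\epsilon_n$ negligible.
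\end{enumerate}
In the plane, $\Xi/\Xi(1)$ is the law~$\nu$ in~\eqref{E:nu}.
\end{proposition}

On the tree we define $\nu:=\Xi/\Xi(1)$. We now integrate over~$M$. A \emph{test function} is a bounded, uniformly continuous $f(s,\phi)\ge0$ that is local in~$\phi$ and vanishes for $s\le-\lambda$, for some~$\lambda$. It may also depend on a position in a compact set. Put
\[
\JJ(f):=\sqrt{2/\pi}\int f(s,\phi)\,\e^{-2s}\dd s\,\Xi(\dd\phi),\qquad q(a):=g^{-3/2}\sqrt{a/m}\;\e^{2g+2a-2m}.
\]
Let $\Gamma(\lambda)$ be the set of sites where $\sqrt\ell\ge m-\lambda$, and let $\EE_\lambda:=\MM\cap\BB\cap\{o\in\Gamma(\lambda)\}$. Let $\EE_{\lambda,r}$ be the part of~$\EE_\lambda$ on which $\Gamma(\lambda)$ has a point at distance more than~$r$ from~$o$.

\begin{corollary}
\label{cor-key}
Let $|u-(m-a-2g)|\le\log^2n$, and assume $a\ge n^{0.94}$ if $|u|\le n^{0.49}$. For $u\in\UU$,
\begin{align}
\label{E:k1}
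E^a\bigl(f(\sqrt{\ell(o)}-m,\phi);\MM\cap\BB\bigr)&=\bigl(\JJ(f)+o(1)\bigr)\,u\,q(a),\\
\label{E:k2}
P^a(\EE_{\lambda,r})&\le\epsilon_{n,r}\,u\,q(a),
\end{align}
where $\lim_r\limsup_n\epsilon_{n,r}=0$. For $u\notin\UU$, with~$\epsilon_n$ negligible,
\begin{equation}
\label{E:k3}
P^a(\EE_\lambda)\le Cn^{0.2}q(a)1_{\{|u|\le n^{0.2}\}}+C\e^{2g+2a-2m}\bigl(\epsilon_n+1_{\{|u|>n^{0.49}\}}\bigr).
\end{equation}
\end{corollary}

\begin{proof}
For $|u|>n^{0.49}$ use \eqref{E:tail}. Otherwise write $M=m+s$. By \eqref{E:tail}, the values $s>\log^2n$ contribute a negligible multiple of~$q(a)$. For $-\lambda\le s\le\log^2n$ we have $v=u+O(\log^2n)$ and $v^2/g\to0$, so the density in \eqref{E:dens} equals $(1+o(1))(2\pi)^{-1/2}g\,q(a)\e^{-2s}$. Part~(3) of the proposition gives \eqref{E:k3}. For $u\in\UU$ it bounds the integrand by $Cuq(a)\e^{-2s}$, and parts (1) and~(2) give the other claims by dominated convergence.
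\end{proof}

\subsection{The structured extremal process}
In the applications, a site~$x$ has a position~$z(x)$, equal to $\theta_n(x)$ or~$x/N$, and is the center of a cell. Call~$x$ a \emph{peak} if the corresponding event $\MM\cap\BB$ occurs, and write~$\phi^x$ for the corresponding field~$\phi$. Following \cite{AB,BL1}, we work with
\[
\zeta_n:=\sum_{x\text{ peak}}\delta_{z(x)}\otimes\delta_{\sqrt{\ell(x)}-m}\otimes\delta_{\phi^x}.
\]

\begin{lemma}
\label{lem-full}
Let~$\sigma$ be a finite random measure such that, for all test functions~$f$,
\begin{equation}
\label{E:Lap}
E\,\e^{-\langle\zeta_n,f\rangle}\longrightarrow E\exp\Bigl\{-\int\sigma(\dd z)\,\JJ\bigl(1-\e^{-f(z,\cdot)}\bigr)\Bigr\}.
\end{equation}
Suppose that for each~$\lambda$, with probability tending to one as $n\to\infty$ and then $r\to\infty$, each point of $\Gamma(\lambda)$ is within distance~$r$ of exactly one peak. Then $\sum_x\delta_{z(x)}\otimes\delta_{\sqrt{\ell(x)}-m}$ tends in law to $\DP_2(\sqrt{2/\pi}\,\Xi(1)\sigma,\DD_\nu)$. Joint convergence with other variables is inherited from~$\zeta_n$.
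\end{lemma}

\begin{proof}
The hypotheses make $|\Gamma(\lambda)|$ tight. Given a test function $f(z,s)$, let $f_r(z,s,\phi)$ be the sum of $f(z,s-\phi_y^+)$ over all~$y$ within distance~$r$ of~$o$. Then $\sum_xf(z(x),\sqrt{\ell(x)}-m)-\langle\zeta_n,f_r\rangle$ tends to zero in probability as $n\to\infty$ and then $r\to\infty$. Apply \eqref{E:Lap} to~$f_r$ and use monotone convergence in~$r$. The limit has finitely many points above each level, by tightness.
\end{proof}

\section{The walk on the tree}
\label{sec-4}

Put $Y_z:=\sqrt{2\omega L_t(z)}$ and $a_0:=\sqrt{2\omega t}$. Given the values of~$Y$ up to generation~$k$, the local times on the subtrees rooted at the vertices $z\in\LL_k$ are independent, with laws~$P^{Y_z}$; see \cite[Lemma~2.1]{AB}. Define
\[
u_z:=a_0+2\omega k-Y_z,\qquad\pi_z:=\sqrt{Y_z/a_0}\;\e^{-2u_z},\qquad\sigma_{k,t}:=\sum_{z\in\LL_k}u_z^+\pi_z\,\delta_{\theta_k(z)}.
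\]
As $|\LL_k|=\e^{2\omega k}$, the bound \eqref{E:dens} with $g=\omega k$ gives, for all $F\ge0$,
\begin{equation}
\label{E:mom}
E\sum_{z\in\LL_k}\pi_zF(u_z)\le\int F(u)\,\frac{\e^{-u^2/2\omega k}}{\sqrt{2\pi\omega k}}\,\dd u.
\end{equation}

\subsection{The intensity measure}
\begin{lemma}
\label{lem-sigma}
Let $c_1:=\slb/\widetilde C_\star$. For fixed~$t$, the measure $\sigma_{k,t}$ tends in law to $c_1\widehat Z_t$ as $k\to\infty$. If $k\to\infty$ and $t\to\infty$ in any manner, it tends in law to $c_1\widehat Z_\infty$.
\end{lemma}

\begin{proof}
By \eqref{E:mom}, the terms with $u_z\le k^{1/5}$ have vanishing mean. For fixed~$t$ we may therefore replace $u_z^+$ by $(u_z-a_0)^+$, and the first claim becomes~\eqref{E:AB2}.

For the second claim, give the edges length~$\omega$ and let~$\mathsf h$ be standard Brownian motion indexed by the resulting metric tree. By \eqref{E:dens}, $Y$ has the transition law of a zero-dimensional Bessel process. We can thus construct it by solving $\dd Y_s=\dd\mathsf h_s-\dd s/(2Y_s)$ along each branch, starting from~$a_0$ and absorbed at zero. Put $X_s:=2s-\mathsf h_s$ and $T:=\omega k$. By \eqref{E:W},
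\[
W_k:=\sum_{z\in\LL_k}X_T\,\e^{-2X_T}\delta_{\theta_k(z)}\longrightarrow c_1\widehat Z_\infty,
\]
where~$X$ is taken along the branch to~$z$. We show that $\sigma_{k,t}-W_k$ tends to zero in total variation, in probability.

The sum of $\e^{-2X_s}$ over the points at depth~$s$ is a positive martingale up to a deterministic factor in $[1,b]$. Hence $\inf X>-\infty$ a.s., and we may work on $\{\inf X\ge-A\}$ for a fixed $A>0$. There $Y_s\le a_0+A+2s$. If $Y_z>0$, then
\[
u_z=X_T+\frac14\log\frac{a_0+A+2T}{a_0+A}+d_z,\qquad d_z:=\int_0^T\Bigl(\frac1{2Y_s}-\frac1{2(a_0+A+2s)}\Bigr)\dd s\ge0.
\]
So for large~$a_0$ the weights of~$z$ in~$\sigma_{k,t}$ and in~$W_k$ are both at most $C(X_T+2A+\log k)\e^{-2X_T}$ in absolute value.

Call~$z$ good if $X_T\ge k^{1/3}$ and $X_s\le A'+s^{2/3}$ for all $s\le T$. Summing over~$z$ with weight $\e^{-2X_T}$ turns~$X$ into a standard Brownian motion. The further weight $(X_T+A)1_{\{\min X\ge-A\}}/A$ turns $X+A$ into a three-dimensional Bessel process. The mean total weight of the bad vertices is thus at most~$CA$ times the Bessel probability of being bad, plus $O(k^{-1/2}\log k)$. This vanishes as $k\to\infty$ and then $A'\to\infty$.

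Now let~$z$ be good and~$a_0$ large. As long as $Y\ge1$ we have $Y_s\ge a_0+2s-A'-s^{2/3}-s/2\ge(a_0+s)/2$, so this bound holds on all of $[0,T]$. It gives $\int_0^s(2Y)^{-1}\le\log(1+s)\le s^{2/3}$, and hence
\[
0\le a_0+A+2s-Y_s\le A+A'+2s^{2/3}.
\]
Therefore $d_z=O(a_0^{-1/3})$, $Y_z/(a_0+A+2T)\to1$ and $u_z/X_T\to1$, uniformly. The ratio of the two weights of~$z$ tends to one.
\end{proof}

\subsection{Limit of the extremal process}
\begin{proof}[Proof of Theorem~\ref{thm-tree} from Proposition~\ref{prop-key}]
The last assertion follows from Lemma~\ref{lem-sigma} by a diagonal argument. If $t_n\to t<\infty$, then with probability tending to one no excursion starts between root times $t$ and~$t_n$, so we may take $t_n=t$. Let $k:=\lfloor n^{0.95}\rfloor$ and
\[
m:=\slb\;m_n(t_n)=a_0+2\omega n-\frac34\log n-\frac14\log\frac{a_0+2\omega n}{a_0\slb}.
\]
The cell of a leaf is the subtree rooted at its ancestor $z\in\LL_k$, so $g=\omega(n-k)$.

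\step{Step 1: The barrier.}
We have $m=a_0+2\omega n-O(\log n)$. By \eqref{E:tail}, the probability that $Y>a_0+2\omega i+\Delta/2$ somewhere in generation~$i$ is at most~$\e^{-\Delta}$. So, with probability tending to one, $\BB$ occurs for all leaves and the peaks are the maximizers in the cells.

\step{Step 2: The conditional intensity.}
Corollary~\ref{cor-key} applies with $a=Y_z$ and $u=u_z$. A cell has $\e^{2g}$ leaves, and
\[
\e^{2g}q(Y_z)=(c_2+o(1))\pi_z,\qquad\e^{2g}\,\e^{2g+2Y_z-2m}\le Cn^2\e^{-2u_z},
\]
where $c_2>0$ depends only on~$b$. By \eqref{E:mom}, the first term of \eqref{E:k3} summed over all leaves has mean $O(n^{0.4}k^{-1/2})=o(1)$. For the second term, \eqref{E:tail} shows that $\sum_z\e^{-2u_z}1_{\{i-1\le u_z<i\}}$ has mean at most $C\e^{-i^2/2\omega k}$ when $i\le2\omega k$. The remaining~$z$ contribute $O(\e^{-2\omega k})$. As $n^{0.98}/k\ge n^{0.03}$, the summed second term has negligible mean. By \eqref{E:mom} again, the vertices with $u_z\notin\UU$ also carry a vanishing part of~$\sigma_{k,t_n}$.

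\step{Step 3: The limit.}
A cell a.s.\ contains at most one peak in $\Gamma(\lambda)$. Conditionally on generation~$k$, the Laplace functional of~$\zeta_n$ is therefore, up to an error vanishing in probability,
\[
\prod_{z\colon u_z\in\UU}\Bigl(1-c_2u_z\pi_z\bigl[\JJ(1-\e^{-f(\theta_k(z),\cdot)})+o(1)\bigr]\Bigr).
\]
The weights $u_z\pi_z$ in this product are uniformly negligible. Lemma~\ref{lem-sigma} thus gives \eqref{E:Lap} with $\sigma=c_1c_2\widehat Z_t$. The second hypothesis of Lemma~\ref{lem-full} follows from Steps 1--2, \eqref{E:k2} and the tightness of~$\sigma_{k,t_n}$.

Dividing the heights by~$\slb$, we get the limit $\DP_{2\slb}(c\widehat Z_t,\DD')$, where $c$ and~$\DD'$ do not depend on the sequence~$(t_n)$. Compare this with \eqref{E:AB1} at $t=1$, for functions of the height only. The Laplace transform of $\widehat Z_1([0,1])$ is strictly decreasing, so $(c,\DD')$ and $(1,\DD)$ have the same Laplace exponent. Hence $\DP_{2\slb}(c\sigma,\DD')$ and $\DP_{2\slb}(\sigma,\DD)$ have the same law for every~$\sigma$.
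\end{proof}

\section{The walk in the plane}
\label{sec-5}

Here $n=\log N$, $m=m_N$ and $\ell=\ell_N$. Put $w:=20\log n$. We use two mesoscopic scales,
\[
k_1:=\lfloor n^{0.95}\rfloor\qquad\text{and}\qquad k_2:=k_1-\lceil4w\rceil.
\]
For $k\in\{k_1,k_2\}$ set $R:=N\e^{-k}$ and $R_\pm:=R\e^{\pm w}$. Partition~$\Z^2$ into dyadic squares with side in $[R\e^{2w},2R\e^{2w})$, called \emph{blocks}. The \emph{grid} is the union of their inner boundaries; it contains the origin.

Let~$\HH_k$ be generated by the sequence of successive positions of the walk in the union of the grid and~$D_N^{\rm c}$, over all time. Given~$\HH_k$, the pieces of the path between these visits are independent, and each lies in a known block. Note that $\HH_{k_2}\subset\HH_{k_1}$.

Call~$x$ \emph{regular} if, for both values of~$k$, the ball $\ball(x,2R_+)$ lies in~$D_N$ and avoids the grid. Only regular sites are allowed to be peaks. Peaks are always defined with the core $K_x:=\ball(x,N\e^{-k_1-w})$, which is an admissible core of $\ball(x,R)$ for both values of~$k$.

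\subsection{Useful lemmas}
\begin{lemma}
\label{lem-apriori}
With probability tending to one, all points of $\Gamma(\lambda)$ are regular and~$\BB$ occurs at all regular sites.
\end{lemma}

\begin{proof}
The variable $\ell(x)$ is dominated by an exponential variable of mean $2G_{D_N}(x,x)$, so $P(x\in\Gamma(\lambda))\le\exp\{2G_{D_N}(x,x)-2m+2\lambda\}$. This is at most $Cn^2N^{-2}$, and only $O(N^2\e^{-w})$ sites are within $2R_+$ of the grid. Within distance $2R_+$ of~$D_N^{\rm c}$, the Beurling estimate gives $G_{D_N}(x,x)\le n-k+w+C$. This proves the first claim.

Let~$Q$ be a dyadic square of side $\e^j\le N$. From any starting point, $E\ell(Q)\le\kappa:=2(n-j+C)$. Kac's moment formula gives $E\ell(Q)^p\le p!\,\kappa^p$, and so $P(\ell(Q)\ge y^2)\le(y^2/\kappa)\e^{1-y^2/\kappa}$ for $y^2\ge\kappa$. Take $y:=2(n-j)+\Delta/2\le m-2j+\Delta$ and use $y^2/\kappa\ge2y-\kappa$. The bound becomes $Cn^2\e^{-2(n-j)-\Delta}$. Now sum over the $O(\e^{2(n-j)})$ squares meeting~$D_N$ and over~$j$.
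\end{proof}

Fix $k\in\{k_1,k_2\}$ and a regular~$x$. An \emph{$x$-excursion} runs from a visit to the outer boundary of $\ball(x,R)$ to the next exit from $\ball(x,R_+)$. Let $\NN_x$ be the number of successive $x$-excursions before the exit from~$D_N$. Let~$\GG_x$ be generated by the rest of the path, including the endpoints of these excursions. Then $\HH_k\subset\GG_x$.

Let $\gamma_i$ be the sum of~$i$ standard exponential variables, independent of everything else. For a function~$F$ on $[0,\infty)$ write $\overline F(i):=EF(\sqrt{2w\gamma_i})$. The next lemma replaces the Markov property of the tree.

\begin{lemma}[Decoupling]
\label{lem-dec}
Let $X\in[0,1]$ be a function of the local time in $\ball(x,R_-)$, and let $F(a):=E^aX$ in the cell $\ball(x,R)$. Uniformly on $\{\NN_x\le n^3\}$,
\[
E(X\,|\,\GG_x)=(1+o(1))\,\overline F(\NN_x)+O(\e^{-n^2}).
\]
\end{lemma}

\begin{proof}
Let $\delta:=w^2\e^{-w}$. An \emph{inner excursion} runs from a hit of $\ball(x,R_-)$ to the next exit from $\ball(x,R)$. The inner excursions determine~$X$.

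Start the walk on the outer boundary of $\ball(x,R)$. By (P2), it hits $\ball(x,R_-)$ before leaving $\ball(x,R_+)$ with probability $\frac12+O(1/R_-)$. Apply (P3) to each of these two sets, and subtract the paths that reach the other set first. We find that the walk hits $\ball(x,R_-)$ first, and does so at~$y$, with probability $\frac12(1+O(\delta))\hm(y)$. Likewise, it leaves $\ball(x,R_+)$ first, and does so at~$y'$, with probability $\frac12(1+O(\delta))$ times the exit probability of~$y'$ from~$x$.

So, given its endpoints, an $x$-excursion contains~$i$ inner excursions with probability $2^{-i-1}$, and they are i.i.d.\ with starting law~$\hm$, up to a density $(1+O(\delta))^{i+1}$. In this reference law, the total number of inner excursions is negative binomial with parameters $\NN_x$ and~$\frac12$.

Under~$P^a$ the inner excursions form a Poisson process. The resistance between $\ball(x,R_-)$ and~$\partial$ is $w+O(1/R_-)$. The same subtraction, performed from distance~$R/2$, shows that the starting points have intensity $(1+O(\delta))\frac{a^2}{2w}\hm$. Taking $a^2=2w\gamma_{\NN_x}$ produces the same reference law, up to a factor $1+O(\delta)$ for each excursion of either kind. Under both laws, more than~$n^4$ inner excursions occur with probability $O(\e^{-n^2})$. Since $n^4\delta\to0$, the claim follows.
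\end{proof}

Enlarging~$D_N$ to a ball about~$x$ and using (P2), we get for $i\ge1$
\begin{equation}
\label{E:geo}
P(\NN_x\ge i)\le p(x/N)\Bigl(1-\frac w{k+C}\Bigr)^{i-1},\qquad p(z):=\min\Bigl\{1,\frac Ck\log\frac C{|z|}\Bigr\}.
\end{equation}
In particular $P(\NN_x>n^3)\le\e^{-n^2}$. A geometric sum of exponential variables is exponential, so $a:=\sqrt{2w\gamma_{\NN_x}}$ obeys $P(a>y)\le p(x/N)\e^{-y^2/2(k+C)}$. With $u:=2k-a$, this gives
\begin{equation}
\label{E:mom2}
E\bigl(\e^{2a-2k};\,a>0,\ i\le u<i+1\bigr)\le Cp(x/N)\,\e^{-i^2/3k},\qquad i\in\Z.
\end{equation}
The event $\{a=0\}$ contributes at most $\e^{-2k}$, which is negligible. The average of~$p$ over the domain is $O(1/k)$.

\subsection{The intensity measure}
We truncate the density in \eqref{E:Jego} and evaluate it through the excursion counts. Set
\[
\Psi(a):=\sqrt k\,(2k-a)\,\e^{2a-2k}1_{\{2k-a\in\UU\}},\qquad\sigma_N:=N^{-2}\sum_{x\text{ regular}}\overline\Psi(\NN_x)\,\delta_{x/N}.
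\]
By the truncation and \eqref{E:mom2},
\begin{equation}
\label{E:small}
\Vert\Psi\Vert_\infty\le\exp\{2k-n^{0.2}\}\qquad\text{and}\qquad E\,\sigma_N(D)\le Cn.
\end{equation}
In particular, the $\sigma_N$-mass of each block is bounded by a negligible constant.

\begin{lemma}
\label{lem-mu}
Let $k\in\{k_1,k_2\}$ and let~$f$ be continuous on~$\overline D$. In the coupling {\rm(P4)}, both $\langle\sigma_N,f\rangle$ and $E(\langle\sigma_N,f\rangle\,|\,\HH_k)$ tend to $\langle\mu^D,f\rangle$ in probability.
\end{lemma}

\begin{proof}
Given~$\HH_k$, the restrictions of~$\sigma_N$ to the blocks are independent. By \eqref{E:small}, the mean conditional variance of $\langle\sigma_N,f\rangle$ is negligible. So it suffices to treat $\langle\sigma_N,f\rangle$. Let $D^*$ be the union of the squares of side~$1/N$ centered at the points $x/N$ with~$x$ regular, and put $u_z:=2k-a_z$.

\step{Step 1: Brownian excursions.}
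For $z\in D^*$ define $\NN_z'$ and~$\GG_z'$ as above, using~$B$ and the circles of radii $\e^{-k}$ and $\e^{w-k}$ about~$z$. Each excursion contributes to~$a_z^2$ an exponential variable of mean~$2w$, whatever its starting point. Given the contribution, the endpoint is uniform up to a factor $1+O(w\e^{-w})$. This follows from the Poisson kernel and the subtraction used in Lemma~\ref{lem-dec}, applied when the path reaches radius $2\e^{-k}$ after its last visit to the inner circle. By Bayes' rule, on $\{\NN_z'\le n^3\}$,
\begin{equation}
\label{E:Bdec}
E\bigl(F(a_z)\,\big|\,\GG_z'\bigr)=\bigl(1+O(n^{-10})\bigr)\,\overline F(\NN_z')\qquad\text{for all }F\ge0.
\end{equation}
Enlarging~$D$ to a disc about~$z$ shows that $\NN'_z$ obeys \eqref{E:geo} and that, for all $z\in D$, the variable~$a_z$ obeys \eqref{E:mom2}.

\step{Step 2: Truncating Jego's measure.}
We claim that \eqref{E:Jego} differs from $1_{D^*}(z)\Psi(a_z)\dd z$ by a measure whose total variation vanishes in probability. By \eqref{E:mom2}, the neighborhoods of the grids contribute $O(n^2\e^{-w})$ in mean. If~$z$ is within $3\e^{w-k_2}$ of~$D^{\rm c}$, then $Ea_z^2\le Cw$ from any starting point, by the Beurling estimate. Kac's formula then gives $P(a_z>y)\le2\e^{-cy^2/w}$, so these~$z$ contribute negligibly. By \eqref{E:mom2} again, the range $|u_z|\le n^{0.2}$ contributes $O(n^{0.4}k^{-1/2})$ in mean, and the range $u_z>n^{0.49}$ contributes negligibly.

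It remains to remove $u_z<-n^{0.2}$. Cover~$D^*$ by $O(\e^{2k+2w})$ discs of radius $\e^{-k-w}$. For~$z$ in one such disc, $\NN_z'$ is at most the number of crossings of a fixed annulus whose radii have logarithmic ratio $w-O(\e^{-w})$. That number obeys \eqref{E:geo}. A union bound shows that, outside an event of probability $O(\e^{2w-2\Delta})$,
\[
y_z:=\sqrt{2w\NN_z'}\le2k+\Delta\qquad\text{for all }z\in D^*.
\]
The Chernoff bound gives $P(\sqrt{2w\gamma_i}>\sqrt{2wi}+r)\le\e^{-r^2/2w}$. Hence, by \eqref{E:Bdec}, on $\{y_z\le2k+\Delta\}$ the conditional mean of $|u_z|\e^{2a_z}1_{\{u_z<-n^{0.2}\}}$ is a negligible multiple of~$\e^{2y_z}$. As $E\e^{2y_z-2k}\le Cn$ by \eqref{E:geo}, the claim follows.

\step{Step 3: From local times to excursion counts.}
Let $X_z:=\Psi(a_z)-E(\Psi(a_z)\,|\,\GG_z')$. This is a function of the excursions about~$z$, so it is $\GG_{z'}'$-measurable when $|z-z'|>2\e^{w-k}$. For such pairs $EX_zX_{z'}=0$. Therefore
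\[
E\Bigl(\int_{D^*}fX_z\,\dd z\Bigr)^2\le C\e^{2w-2k}\Vert\Psi\Vert_\infty\int_{D^*}E\Psi(a_z)\,\dd z\longrightarrow0.
\]
Together with \eqref{E:Bdec}, Step~2 and Jego's theorem, this gives $\int_{D^*}f\,\overline\Psi(\NN_z')\dd z\to\langle\mu^D,f\rangle$ in probability.

\step{Step 4: From Brownian motion to the walk.}
With probability tending to one, the bound in (P4) holds and both paths exit before time~$N$. By the Beurling estimate, applied to each path separately, we may also assume that between the two exit times the paths stay within $N^{-1/6}$ of~$\partial D$. Let $\epsilon:=N^{-1/3}$ and let~$z$ lie in the square centered at~$x/N$. On the event just described, $\NN_x=\NN_z'$ unless~$B$ has a near miss. By this we mean that it crosses the annulus about~$z$ with radii $\e^{-k}+\epsilon$ and $\e^{w-k}-\epsilon$, in either direction, and then retreats radially by~$\e^{-k}$ before advancing by another~$2\epsilon$.

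The mean number of crossings before~$\tau_D$ is $O(n)$, and each is a near miss with conditional probability $O(\epsilon\e^k)$. Since $\overline\Psi\le\e^{2k}=N^{o(1)}$, replacing $\NN_z'$ by~$\NN_x$ on this event costs $N^{-1/3+o(1)}$ in mean.
\end{proof}

\subsection{Limit of the extremal process}
\begin{proof}[Proof of Theorem~\ref{thm-plane} from Proposition~\ref{prop-key}]
We work in the coupling (P4).

\step{Step 1: The conditional intensity.}
For the cell $\ball(x,R)$ we have $g=n-k+\kappa_0+o(1)$. Thus Corollary~\ref{cor-key} applies with $u=2k-a$. Moreover, $\e^{2g+2a-2m}\le Cn^2N^{-2}\e^{2a-2k}$ and
\[
q(a)=(\e^{2\kappa_0}+o(1))\,N^{-2}\sqrt k\;\e^{2a-2k}\qquad\text{for }|u|\le n^{0.49}.
\]
Take $a=\sqrt{2w\gamma_{\NN_x}}$. By \eqref{E:mom2}, the right side of \eqref{E:k3} summed over~$x$ has mean $O(n^{0.4}k^{-1/2})=o(1)$.

Now let $k=k_1$. We condition each term of $\langle\zeta_n,f\rangle$ on~$\GG_x$, apply Lemma~\ref{lem-dec} and \eqref{E:k1}, and then condition on~$\HH_{k_1}$. Lemma~\ref{lem-mu} yields, in probability,
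\begin{equation}
\label{E:int}
E\bigl(\langle\zeta_n,f\rangle\,\big|\,\HH_{k_1}\bigr)\longrightarrow\e^{2\kappa_0}\int\mu^D(\dd z)\,\JJ\bigl(f(z,\cdot)\bigr).
\end{equation}
By \eqref{E:small}, the largest contribution of a single block to the left side tends to zero in probability.

\step{Step 2: Peaks are isolated.}
Let $X_r$ count the peaks $x\in\Gamma(\lambda)$ for which some $y\in\Gamma(\lambda)$ satisfies $r<|y-x|<N\e^{-k_2-w}$. Repeat Step~1 with $k=k_2$ and with \eqref{E:k2} in place of~\eqref{E:k1}. This shows that $E(X_r\,|\,\HH_{k_2})\to0$ in probability as $n\to\infty$ and then $r\to\infty$. By the conditional Markov inequality, the same holds for $E(X_r\,|\,\HH_{k_1})$ and for~$X_r$.

\step{Step 3: The Poisson limit.}
Distinct peaks in $\Gamma(\lambda)$ are a.s.\ at distance at least $N\e^{-k_1-w}$, and a $k_1$-block has diameter less than $N\e^{-k_2-w}$. So if such a block contains two or more peaks in $\Gamma(\lambda)$, they are all counted by~$X_r$. Write $\zeta_n^A$ for the part of~$\zeta_n$ coming from a block~$A$. If $f$ vanishes for $s\le-\lambda$, then
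\[
\sum_A\bigl|1-\e^{-\langle\zeta_n^A,f\rangle}-\langle\zeta_n^A,1-\e^{-f}\rangle\bigr|\le X_r.
\]
The $\zeta_n^A$ are independent given~$\HH_{k_1}$. Steps 1 and~2 thus give, in probability,
\[
E\bigl(\e^{-\langle\zeta_n,f\rangle}\,\big|\,\HH_{k_1}\bigr)\longrightarrow\exp\Bigl\{-\e^{2\kappa_0}\int\mu^D(\dd z)\,\JJ\bigl(1-\e^{-f(z,\cdot)}\bigr)\Bigr\}.
\]
The $\sigma$-field $\HH_{k_1}$ determines the rescaled path up to a time change and an error~$o(1)$, and Brownian motion is a measurable function of its unparametrized path. Every bounded function of~$B$ is therefore within $o(1)$ in~$L^1$ of an $\HH_{k_1}$-measurable variable. This proves \eqref{E:Lap} jointly with the path, with $\sigma=\e^{2\kappa_0}\mu^D$.

\step{Step 4: Clusters.}
Suppose that $X_r=0$ and that the event in Lemma~\ref{lem-apriori} occurs. Given $y_0\in\Gamma(\lambda)$, let $y_{i+1}$ maximize~$\ell$ on~$K_{y_i}$. The sequence stays in $\Gamma(\lambda)$ and ends at a peak~$x$. If $|y_{i+1}-x|\le r$, then $|y_i-x|<N\e^{-k_2-w}$, and $X_r=0$ forces $|y_i-x|\le r$. By induction $|y_0-x|\le r$, and no other peak is that close to~$y_0$. Lemma~\ref{lem-full} now gives the theorem, with $c_\bullet=\sqrt{2/\pi}\,\e^{2\kappa_0}\,\Xi(1)$.
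\end{proof}

\section{Discrete time and fixed number of steps}
\label{sec-6}

Given the discrete path, the variables $\sqrt{\ell_N(x)}$ are independent. If $V_N(x)=V\ge1$, the density of $\sqrt{\ell_N(x)}$ is proportional to $y^{2V-1}\e^{-y^2/\pi}$, and $\sqrt{\ell_N(x)}-\sqrt{\pi V}$ tends to $\NN(0,\pi/4)$ as $V\to\infty$. We have to remove this noise. A similar task for thick points was carried out in~\cite{ABL}.

Let~$\TT$ be the operation that adds an independent $\NN(0,\pi/4)$ variable to the height of each point of a point process on $E\times\R$.

\begin{lemma}
\label{lem-inj}
Among point processes~$\eta$ such that $\TT\eta$ a.s.\ has finitely many points above each level, the law of~$\TT\eta$ determines that of~$\eta$.
\end{lemma}

\begin{proof}
Let $\beta(s):=1-\frac12P(\NN(s,\pi/4)>0)$. For $p\ge0$ define a measure on $(E\times\R)^p$ by
\[
\rho_p(F):=E\sum F(x_1,\dots,x_p)\prod\beta(s).
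\]
The sum is over $p$-tuples of distinct points of~$\eta$, and the product is over the heights of all other points. The convolution of~$\rho_p$ with the Gaussian kernel is the same expression for~$\TT\eta$, with the product replaced by $2^{-i}$, where~$i$ counts the other points above zero. On positive heights this convolution is thus finite and determined by the law of~$\TT\eta$. For any fixed set of positions, its density is, up to an explicit factor, the Laplace transform of $\e^{-2|s|^2/\pi}\rho_p$. A Laplace transform that is finite on an open set determines the measure, so~$\rho_p$ is determined.

By the Borel--Cantelli lemma, the sum of $1-\beta$ over the points of~$\eta$ is finite. Let $f\ge0$ be continuous with compact support. For small $\epsilon>0$ we have $\e^{-\epsilon f}\ge\beta$, and expanding the product gives $E\e^{-\epsilon\langle\eta,f\rangle}=\sum_p\rho_p((\e^{-\epsilon f}-\beta)^{\otimes p})/p!$. This determines the law of $\langle\eta,f\rangle$.
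\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-disc}]
Let $\eta_N^\circ$ be the extremal process of $\sqrt{\pi V_N}$. In passing to~$\eta_N$, each of its points above a fixed level moves up independently with probability at least~$1/3$. So the number of such points and the upper tail of the maximum are tight, by Theorem~\ref{thm-plane}.

No point of~$\eta_N$ comes from far below. Indeed, the logarithmic derivative of the above density is at most $-\frac2\pi(y-\sqrt{\pi V})$ for $y\ge\sqrt{\pi V}$. Hence, if $\sqrt{\pi V_N(x)}\le m_N-A$ with $A>\lambda+1$,
\[
P\bigl(x\in\Gamma(\lambda)\,\big|\,S\bigr)\le\e^{-2(A-\lambda-1)/\pi}P\bigl(x\in\Gamma(\lambda+1)\,\big|\,S\bigr).
\]
The sum over~$x$ of the probabilities on the right is tight, because $|\Gamma(\lambda+1)|$ is tight and is conditionally a sum of independent indicators. Letting $A\to\infty$, we see that every subsequential limit $(B,\eta^\circ)$ has the property that, given~$B$, the process $\TT\eta^\circ$ is $\DP_2(c_\bullet\mu^D,\DD_\nu)$.

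Let $\mathsf P_\kappa$ be the law of the heights in $\DP_2(c_\bullet\sigma,\DD_\nu)$ when~$\sigma$ has mass~$\kappa$. It is the shift of~$\mathsf P_1$ by $\frac12\log\kappa$. Since $\mu^D(D)>0$, one of these laws, and hence each, has a preimage $\mathsf P_\kappa^\circ$ under~$\TT$. The preimage is unique by Lemma~\ref{lem-inj}. As~$\TT$ commutes with shifts and superpositions, $\mathsf P^\circ_\kappa$ is the shift of~$\mathsf P^\circ_1$ by $\frac12\log\kappa$, and independent samples of $\mathsf P^\circ_\kappa$ and $\mathsf P^\circ_{\kappa'}$ superpose to~$\mathsf P^\circ_{\kappa+\kappa'}$.

By Maillard's theorem~\cite{M}, a point process on~$\R$ with this stability property is a Poisson process of intensity $\e^{-2s}\dd s$ with i.i.d.\ decorations. Our process is non-zero and bounded above. We may therefore recenter the decorations at their maxima, which produces a law~$\DD_\circ$ and multiplies the intensity by some $c_\circ\in(0,\infty)$. Then~$\TT$ maps $\DP_2(c_\circ\mu^D,\DD_\circ)$ to $\DP_2(c_\bullet\mu^D,\DD_\nu)$, as is seen by restricting to disjoint sets of positions. Lemma~\ref{lem-inj} identifies the conditional law of~$\eta^\circ$.
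\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-ET}]
Take $N:=\sqrt{T/2}$, so that $m_N=\log T-\log\log T+o(1)$. Fix $s\in\R$ and a disc~$D$, and work on the event that the walk leaves~$D_N$ at a time $\tau>T$. Let $A_T\subset A_\tau$ be the sets of sites with more than $(m_N+s)^2/\pi$ visits at times $T$ and~$\tau$.

By Theorem~\ref{thm-disc}, $|A_\tau|$ is tight. Since~$\mu^D$ has no atoms, $A_\tau$ is unlikely to meet $\ball(S_T,\epsilon N)$ when~$\epsilon$ is small. Given the first~$T$ steps, a point of~$A_T$ outside this ball comes within distance~$\epsilon'N$ of $S[T,\tau]$ with probability $O_\epsilon(1/\log(1/\epsilon'))$. Conversely, a point of~$A_\tau$ that is not visited during $[T,\tau]$ lies in~$A_T$. So, with probability tending to one as $N\to\infty$ and then $\epsilon'\downarrow0$,
\[
A_T=\bigl\{x\in A_\tau\colon\dist(x,S[T,\tau])>\epsilon'N\bigr\}.
\]
By the joint convergence with the path, the limiting probability of $\{A_T=\emptyset\}$ given~$B$ equals $\exp\{-\mathcal Z\e^{-2s}\}$ on $\{\tau_D>1\}$, with~$\mathcal Z$ as stated. The event does not involve~$D$, so neither does~$\mathcal Z$, and we can let~$D$ increase to~$\R^2$. Comparison with the exit time from a small disc~$D_0$ gives $\mathcal Z\ge\frac12c_\circ\mu^{D_0}(D_0)>0$ on $\{\tau_{D_0}<1\}$, so $\mathcal Z>0$ a.s. Thus $\sqrt{\pi V_T^\star}-m_N$ tends in law to $\frac12(\log\mathcal Z+\mathsf G)$. Squaring gives the claim.
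\end{proof}

\section{Proof of the one-point estimate}
\label{sec-7}

It remains to prove Proposition~\ref{prop-key}. We treat both kinds of cells at once. Put
\[
\fr(y):=g-G(o,y),\qquad\Lambda_t:=\{\text{sites }y\colon\fr(y)\le t\}.
\]
Thus $\fr(o)=0$ and $\fr(\partial)=g$. In the plane, $\fr(y)=\fa(y-o)+O(1/R)$. On the tree, $\fr(y)$ is~$\omega$ times the height of the common ancestor of $o$ and~$y$. In both cases $|\Lambda_t|\le C\e^{2t}$ and $G(y,y)\le g+C$.

\subsection{A radial decomposition of the GFF}
The following is an exact discrete form of the splitting of the continuum GFF into its circle averages and an independent remainder. It plays the role of the concentric decomposition of~\cite{BL1}.

\begin{lemma}
\label{lem-rad}
The GFF~$h$ on the cell, with $h_\partial=0$, can be realized so that
\[
h_o-h_y=H_{\fr(y)}+\chi_y,\qquad y\in U\cup\{\partial\},
\]
where~$H$ is a standard Brownian motion and~$\chi$ is an independent centered Gaussian field. Moreover, $\chi_o=\chi_\partial=0$ and $\Var\chi_y\le\fr(y)+C$.
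\end{lemma}

\begin{proof}
The field $h_o-h$ is the GFF pinned at~$o$. So the variance of $\sum_y\alpha_y(h_o-h_y)$ is the supremum of $(\sum_y\alpha_yf(y))^2$ over~$f$ with $f(o)=0$ and Dirichlet energy at most one. The variance of $\sum_y\alpha_yH_{\fr(y)}$ is the supremum of the same expression over $f=F\circ\fr$ with $F(0)=0$ and $\int_0^g(F')^2\le1$.

For an edge~$e$ of conductance~$c_e$, let $I_e$ be the interval between the values of~$\fr$ at its ends. Since~$\fr$ is the potential of a unit current, $\sum_ec_e|I_e|1_{I_e}=1$ a.e.\ on $[0,g]$. By Cauchy--Schwarz, the energy of $F\circ\fr$ is at most $\sum_ec_e|I_e|\int_{I_e}(F')^2=\int_0^g(F')^2$. The difference of the two covariances is therefore positive semidefinite, and we take it as the covariance of~$\chi$. Finally, $\Var\chi_y=G(y,y)-G(o,y)$.
\end{proof}

Define
\[
\xi_y:=2\fr(y)+\chi_y,\qquad\psi_y:=H_{\fr(y)}+\xi_y.
\]
Write~$P$ for the law above and~$P_v$ for the law under which~$H$ is instead a Brownian bridge from~$0$ to~$v$ on $[0,g]$. Since $H_g=h_o$, the field $\Phi:=M-\psi$ under~$P_v$ is the GFF with boundary values~$M$ at~$o$ and $a=M-2g-v$ at~$\partial$. Under~$P$, the covariances converge locally as $n\to\infty$. In the plane the limit of~$\psi$ is the field $\varphi+2\fa$ of~\eqref{E:nu}.

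\begin{lemma}
\label{lem-obs}
For $t\ge1$ and $z\ge0$ we have $P(\min_{\Lambda_t}\xi<-z)\le Ct\e^{-2z}$. For $1\le t\le g/2$,
\[
P\Bigl(\min_{\Lambda_t}\psi>H_t+2t^{1/10}\Bigr)\le C\exp\{-ct^{1/10}\}.
\]
\end{lemma}

\begin{proof}
We have $P(\xi_y<-z)\le\e^{-4\fr(y)-2z}E\e^{-2\chi_y}\le C\e^{-2\fr(y)-2z}$. A union bound gives the first claim.

For the second, let~$t$ be large and put $z:=t^{1/10}$. Choose a square, or a subtree, that has $\e^{2t+O(1)}$ sites, avoids~$o$, and lies in $\{\fr\le t\}$ together with its boundary. Let~$h''$ be the zero-boundary part of~$h$ on this set. The function $y\mapsto\Cov(H_t,h_o-h_y)=\fr(y)$ is harmonic there. Hence~$h''$ is independent of the pair $(H_t,h-h'')$, and so of $\vartheta_y:=h_o-h_y-H_t+h''_y$. At the sites of the chosen set,
\[
\psi_y-H_t\le2t-h_y''+\vartheta_y,\qquad\Var\vartheta_y+\Var h_y''=\Var\chi_y+t-\fr(y)\le t+C.
\]
By Lemma~\ref{lem-low}, $\max h''\ge2t-z$ with probability $1-C\e^{-cz}$. A site with $\Var h_y''\le t-2z$ reaches this level with probability at most $\e^{-2t-2z}$. So, outside an event of probability $C\e^{-cz}$, the maximizer~$y$ of~$h''$ has $\Var\vartheta_y\le2z+C$ and then, by independence, $\vartheta_y\le z$.
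\end{proof}

\subsection{The ballot estimate}
Given thresholds $\tau_y\in[-\lambda,\lambda]$, let $A_t=A_t(\tau)$ be the event that $\psi_y\ge\tau_y$ for all $y\in\Lambda_t\smallsetminus\{o\}$. Constants may depend on~$\lambda$.

\begin{lemma}
\label{lem-Xi}
For $1\le t\le g/2$ we have $P(A_t)\le Ct^{-2/5}$ and $E(H_t^+;A_t)\le C$. There is a finite non-zero measure~$\Xi$ on $[0,\infty)^{\mathbb S}$ with the following property. If~$F$ is bounded, continuous and local, and $\tau_y\to0$ as $n\to\infty$ for all~$y$ within distance~$r$ of~$o$, then
\begin{equation}
\label{E:Xi}
\limsup_{n\to\infty}\bigl|E(F(\psi)H_J^+;A_J)-\Xi(F)\bigr|\le\epsilon_r,
\end{equation}
where $\epsilon_r=\epsilon_r(F,\lambda)\to0$ as $r\to\infty$. In the plane, $\Xi/\Xi(1)$ is given by~\eqref{E:nu}.
\end{lemma}

\begin{proof}
Let~$T$ be the least value of $\fr(y)$ over the sites $y\ne o$ with $\psi_y<\tau_y$. Given~$\chi$, this is a stopping time for~$H$, and $A_t=\{T>t\}$. Outside an event of probability $Ct^{-10}$,
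\begin{equation}
\label{E:good}
\min_{\Lambda_t}\xi\ge-t^{1/10}\qquad\text{and}\qquad H_s\ge-Ct^{1/10}\ \text{ for all }s\le T\wedge t.
\end{equation}
For the second bound, apply Lemma~\ref{lem-obs} at the integers $s\in[t^{1/10},t]$, noting that $\min_{\Lambda_s}\psi\ge-\lambda$ for $s<T$. Then bound the oscillation of~$H$ on $[0,t^{1/10}+1]$ and on unit intervals by~$t^{1/10}$.

If $T\le t$, then \eqref{E:good} gives $|H_T|\le Ct^{1/10}$, because $H_T<\tau_y-\xi_y$ for some $y\in\Lambda_t$. The reflection principle gives $P(A_t)\le Ct^{-2/5}$. Using Cauchy--Schwarz on the exceptional event, we get
\begin{equation}
\label{E:neg}
E(H_t^-;A_t)+E\bigl(|H_T|;\,t/2<T\le t\bigr)\le Ct^{-3/10}.
\end{equation}
Let $t\le t'\le g/2$ and let~$F$ be a bounded function of~$\psi$ on~$\Lambda_t$. Optional stopping and a dyadic sum yield
\begin{equation}
\label{E:Cauchy}
\bigl|E(FH_{t'};A_{t'})-E(FH_t;A_t)\bigr|=\bigl|E(FH_T;\,t<T\le t')\bigr|\le C\Vert F\Vert_\infty t^{-3/10}.
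\end{equation}
In particular, $E(H_t^+;A_t)$ is bounded.

Fix~$t$ outside the countable set of limit values of~$\fr$. If $\tau\to0$ on~$\Lambda_t$, then $E(FH_t;A_t)$ converges as $n\to\infty$ to the same expression $\Xi_t(F)$ for the limit field with $\tau=0$. By \eqref{E:Cauchy}, the signed measures~$\Xi_t$ converge in total variation on each finite set of coordinates as $t\to\infty$. The limits are consistent, and they are non-negative by~\eqref{E:neg}. They define~$\Xi$. Choosing $t=t(r)\to\infty$ so that~$\Lambda_t$ lies within distance~$r$ of~$o$, we get \eqref{E:Xi} from \eqref{E:neg} and~\eqref{E:Cauchy}.

From now on let $\tau=0$. By Lemma~\ref{lem-obs}, there is~$C_0$ such that $\xi_y\ge-C_0-\fr(y)^{1/10}$ at all sites with probability at least~$\frac12$. Let $t_0>0$ be a uniform lower bound on~$\fr$ at the sites other than~$o$. By independence,
\[
E(H_J^+;A_J)\ge\tfrac12E\bigl(H_J;\ H_s\ge C_0+s^{1/10}\text{ for all }s\in[t_0,J]\bigr).
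\]
Given $H_{t_0}>0$, the last expectation is $H_{t_0}$ times the probability that a three-dimensional Bessel process stays above this curve until time~$J$. That process a.s.\ grows faster than~$s^{1/4}$, so the right side is bounded below uniformly in~$J$. Hence $\Xi(1)>0$.

Finally, let $s:=t^{2/5}$. On \eqref{E:good}, the event~$A_t$ lies between the two events $A_s\cap\{\min_{[s,t]}H\ge\pm Ct^{1/10}\}$. Since $t^{1/10}P(A_s)\to0$, the reflection principle shows that, for the limit field and $F\ge0$,
\[
E(F;A_t)=\sqrt{2/(\pi t)}\,\bigl(\Xi(F)+o(1)\bigr)\qquad\text{as }t\to\infty.
\]
A Euclidean ball of radius~$\e^t$ lies between $\Lambda_{t-C}$ and~$\Lambda_{t+C}$. This identifies $\Xi/\Xi(1)$ with~\eqref{E:nu}.
\end{proof}

For $c\in\R$ let $\CC_c:=\{H_t\ge c\Delta\text{ for all }t\in[J,g]\}$.

\begin{lemma}
\label{lem-bridge}
Fix~$c$ and a bounded local $F\ge0$. Uniformly in $|v|\le2n^{0.49}$ and in the thresholds, up to a negligible additive error,
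\[
E_v\bigl(F(\psi);A_J\cap\CC_c\bigr)=\frac{2(v-c\Delta)^+}g\Bigl(E\bigl(F(\psi)H_J^+;A_J\bigr)+o(1)\Bigr).
\]
\end{lemma}

\begin{proof}
At negligible cost we restrict to $|H_J|\le n^{0.3}$. There the density of~$P_v$ with respect to~$P$ on $\sigma(\chi,H_{[0,J]})$ is $1+o(1)$. The conditional probability of~$\CC_c$ is
\[
1-\exp\Bigl\{-\frac{2(H_J-c\Delta)^+(v-c\Delta)^+}{g-J}\Bigr\}=(1+o(1))\frac{2(H_J-c\Delta)^+(v-c\Delta)^+}g.
\]
We may replace $(H_J-c\Delta)^+$ by~$H_J^+$, because $\Delta P(A_J)\le Cn^{0.1-0.16}\to0$.
\end{proof}

\subsection{Swapping the conditioned local time for the GFF}
\begin{lemma}
\label{lem-swap}
Let $a,M,v$ be as in Proposition~\ref{prop-key}. On an extension of the probability space of~$P_v$ there are non-negative fields $\tilde\ell$ and~$\fe$ on~$U$, with $\fe_o=0$, such that
\begin{equation}
\label{E:swap}
\tilde\ell(y)+\fe_y=(M-\psi_y)^2\qquad\text{and}\qquad E_v\exp\Bigl\{\frac{c\,\fe_y}{1+\fr(y)}\Bigr\}\le2.
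\end{equation}
For functions $X\in[0,1]$ we have $E^{a,M}X(\ell)=(1+o(1))E_vX(\tilde\ell)$, uniformly and up to a negligible additive error.
\end{lemma}

\begin{proof}
Cut the path at its visits to $\{o,\partial\}$. Observed on this set, the walk is a two-state chain with jump rate~$1/g$. Under $P^{a,M}$ we thus obtain the two Poisson processes of Lemma~\ref{lem-iso} and, independently, $2\mathsf K$ crossings. By reversibility, the direction of a crossing does not affect the law of its local time. With $\beta:=aM/g\ge n^{0.94}$, the description of $\ell(o)$ before \eqref{E:dens} gives
\[
P^{a,M}(\mathsf K=i)=\frac{(\beta/2)^{2i-1}}{i!\,(i-1)!\,I_1(\beta)},\qquad i\ge1.
\]
Let~$\Pi$ be the Poisson$(\beta)$ number of crossings in Lemma~\ref{lem-iso}. Then
\[
\frac{P^{a,M}(\mathsf K=i)}{P(\lfloor\Pi/2\rfloor=i)}=\frac{2i}\beta\binom{2i}i4^{-i}\,\frac{\e^\beta}{I_1(\beta)}\Bigl(1+\frac\beta{2i+1}\Bigr)^{-1}.
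\]
This is $1+o(1)$ for $|2i-\beta|\le\beta^{2/3}$ and at most $C\sqrt{i/\beta}$ for all~$i$. The values outside this range therefore have negligible probability under both laws.

Let $\tilde\ell$ be the local time of the two Poisson processes and the first $2\lfloor\Pi/2\rfloor$ crossings, with $\tilde\ell(o):=M^2$. Off~$o$, let~$\fe$ be $(h')^2$ plus the local time of the remaining crossing, if there is one. By Lemma~\ref{lem-iso}, $\tilde\ell+\fe$ has the law of $(M-\psi)^2$. As in~\cite{Zhai}, we make this an identity by sampling $(H,\chi)$ from its conditional law.

We have $\Var h_y'\le\Var(h_o-h_y)\le2\fr(y)+C$. A crossing that visits~$y$ leaves there an exponential local time of mean $2\Var h_y'$. This gives the moment bound.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-key}]
By Lemma~\ref{lem-swap}, we may work under~$P_v$ with~$\tilde\ell$ in place of~$\ell$.

\step{Step 1: A good event.}
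Let~$Q$ be a probe of scale~$j$, and write $\psi(Q)$ for the average of~$\psi$ over~$Q$. The average of $(\fr-j)^2$ over~$Q$ is bounded, and so are the mean and variance of $\psi(Q)-2j-H_j$. On the tree these quantities vanish. In the plane they are computed from (P1). Indeed, under~$P$ the average of $h_o-h$ over~$Q$ has variance $j+O(1)$ and covariance $j+O(1)$ with~$H_j$. Passing to~$P_v$ reduces the variance and shifts the mean by $O(v/g)$.

Outside an event of negligible probability, the following therefore hold:
\begin{enumerate}
\item[(a)] $\fe_y\le CJ^2$ on~$\Lambda_J$, and $|\chi_y|\le2\fr(y)+\Delta/2$ at all sites;
\item[(b)] $|H|\le n^{0.6}$ on $[0,g]$, and~$H$ oscillates by at most~$\Delta$ on intervals of length $\log^2n$;
\item[(c)] for every probe, $|\psi(Q)-2j-H_j|\le\log^2n$, and the averages of~$\fe$ and of $(\psi-2j)^2$ over~$Q$ are at most $n\log^2n$.
\end{enumerate}
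Here (a) follows from \eqref{E:swap}, Lemma~\ref{lem-obs} and union bounds. The last part of~(c) follows from Jensen's inequality, because $\fe_y/n$ and $(\psi_y-2\fr(y))^2/n$ have uniformly bounded small exponential moments. We work on this event.

\step{Step 2: The sites.}
By (a) and (b), $\psi_y\le4\fr(y)+2n^{0.6}$. On~$\Lambda_J$ we thus have $M-\psi_y\ge g$, and \eqref{E:swap} gives
\begin{equation}
\label{E:in}
0\le\phi_y-\psi_y\le CJ^2/g\le n^{-0.1}.
\end{equation}
At every site, $\sqrt{\tilde\ell(y)}\le|M-\psi_y|$ and $2M-\psi_y\ge a$. Hence $\phi_y\ge\min\{\psi_y,a\}$. On~$\CC_1$ it follows from~(a) that $\phi_y\ge\Delta/2$ at all sites outside~$\Lambda_J$.

\step{Step 3: The probes.}
By (c), $\tilde\ell(Q)=(M-\psi(Q))^2+O(n\log^2n)$. Also $M-\psi(Q)\ge a/2$ and $n\log^2n/a=o(\Delta)$. Therefore
\[
\sqrt{\tilde\ell(Q)}=m-2j-H_j+o(\Delta).
\]
The scales of the probes lie in $[J,g]$, and each point of this interval is within $\log^2n$ of one of them. By (b), $\CC_1\subset\BB\subset\CC_{-3}$.

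\step{Step 4: Conclusion.}
Let $\tau^-:=-n^{-0.1}$. Let~$\tau^r$ equal zero within distance~$r$ of~$o$ and $\lambda+1$ elsewhere. Steps 2 and~3 give
\[
A_J(\tau^r)\cap\CC_1\ \subset\ \MM\cap\BB\cap\II_{r,\lambda}\ \subset\ \MM\cap\BB\ \subset\ A_J(\tau^-)\cap\CC_{-3}.
\]
Lemma~\ref{lem-bridge} for the last event, with the bound $E(H_J^+;A_J)\le C$, gives part~(3).

Now let $v\ge\frac12n^{0.2}$, so that $\Delta=o(v)$. By \eqref{E:in}, $F(\phi)=F(\psi)+o(1)$. By Lemmas \ref{lem-Xi} and~\ref{lem-bridge}, the expectation of~$F$ on the last event is $\frac{2v}g(\Xi(F)+o(1))$. On the first event it is at least $\frac{2v}g(\Xi(F)-\epsilon_r-o(1))$. Letting $r\to\infty$ gives part~(1), and taking $F=1$ gives part~(2). The law~$\nu$ was identified in Lemma~\ref{lem-Xi}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{A} Y.~Abe. Extremes of local times for simple random walks on symmetric trees. \emph{Electron. J. Probab.} 23 (2018).

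\bibitem{AB} Y.~Abe and M.~Biskup. Extremal process of the local time of simple random walk on a regular tree. arXiv:2506.09592.

\bibitem{ABL} Y.~Abe, M.~Biskup and S.~Lee. Exceptional points of discrete-time random walks in planar domains. \emph{Electron. J. Probab.} 28 (2023).

\bibitem{ABR} L.~Addario-Berry and B.~Reed. Minima in branching random walks. \emph{Ann. Probab.} 37 (2009).

\bibitem{ALS} J.~Aru, T.~Lupu and A.~Sep\'ulveda. The first passage sets of the 2D Gaussian free field: convergence and isomorphisms. \emph{Commun. Math. Phys.} 375 (2020); arXiv:1805.09204.

\bibitem{BK} J.D.~Biggins and A.E.~Kyprianou. Measure change in multitype branching. \emph{Adv. Appl. Probab.} 36 (2004).

\bibitem{BL1} M.~Biskup and O.~Louidor. Full extremal process, cluster law and freezing for the two-dimensional discrete Gaussian Free Field. \emph{Adv. Math.} 330 (2018).

\bibitem{BL2} M.~Biskup and O.~Louidor. A limit law for the most favorite point of simple random walk on a regular tree. arXiv:2111.09513.

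\bibitem{BZ} M.~Bramson and O.~Zeitouni. Tightness of the recentered maximum of the two-dimensional discrete Gaussian free field. \emph{Comm. Pure Appl. Math.} 65 (2012).

\bibitem{CLS} A.~Cortines, O.~Louidor and S.~Saglietti. A scaling limit for the cover time of the binary tree. \emph{Adv. Math.} 391 (2021).

\bibitem{DPRZ} A.~Dembo, Y.~Peres, J.~Rosen and O.~Zeitouni. Thick points for planar Brownian motion and the Erd\H os--Taylor conjecture on random walk. \emph{Acta Math.} 186 (2001).

\bibitem{DRZ} A.~Dembo, J.~Rosen and O.~Zeitouni. Limit law for Brownian cover time of the two dimensional torus. arXiv:2610.03555.

\bibitem{Ding} J.~Ding. Exponential and double exponential tails for maximum of two-dimensional discrete Gaussian free field. \emph{Probab. Theory Related Fields} 157 (2013).

\bibitem{EKMRS} N.~Eisenbaum, H.~Kaspi, M.B.~Marcus, J.~Rosen and Z.~Shi. A Ray--Knight theorem for symmetric Markov processes. \emph{Ann. Probab.} 28 (2000).

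\bibitem{ET} P.~Erd\H os and S.J.~Taylor. Some problems concerning the structure of random walk paths. \emph{Acta Math. Acad. Sci. Hungar.} 11 (1960).

\bibitem{J1} A.~Jego. Critical Brownian multiplicative chaos. \emph{Probab. Theory Related Fields} 180 (2021); arXiv:2005.14610.

\bibitem{J2} A.~Jego. Characterisation of planar Brownian multiplicative chaos. \emph{Commun. Math. Phys.} 399 (2023).

\bibitem{LL} G.F.~Lawler and V.~Limic. \emph{Random Walk: A Modern Introduction}. Cambridge University Press, 2010.

\bibitem{LS} O.~Louidor and S.~Saglietti. A limit in law for the cover time and last visited vertex of wired planar domains. arXiv:2602.21277.

\bibitem{M} P.~Maillard. A note on stable point processes occurring in branching Brownian motion. \emph{Electron. Commun. Probab.} 18 (2013).

\bibitem{R} J.~Rosen. Tightness for thick points in two dimensions. arXiv:2203.14394.

\bibitem{Zhai} A.~Zhai. Exponential concentration of cover times. \emph{Electron. J. Probab.} 23 (2018).

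\bibitem{Zhou} Y.~Zhou. A limit law for the cover time of the two-dimensional discrete torus. arXiv:2610.01852.

\end{thebibliography}

\end{document}
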